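\documentclass[10pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}

\newcommand{\eps}{\varepsilon}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Sone}{\mathbb{S}^1}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\m}{\mathrm{mod}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ctr}{ctr}

\begin{document}

\title{The Teichm\"uller distance and the Liouville current}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that on every hyperbolic Riemann surface the Teichm\"uller distance
is given, up to an absolute additive constant, by the logarithm of the norm of
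an explicit integral operator built from the Liouville current. We apply this
to the rate of approach to Thurston's boundary, and we find the sharp order in
Ahlfors' three point theorem for quasicircles.
\end{abstract}

\maketitle

\section{Introduction}

A hyperbolic Riemann surface $X$ is the quotient of the hyperbolic plane $\HH$
by a torsion free Fuchsian group $G$. We make no assumption on $G$, so $X$ may
be closed, of infinite type, or $\HH$ itself. A point of the Teichm\"uller
space $T(X)$ is represented by a quasisymmetric map $h$ of the ideal boundary
$\Sone$ which conjugates $G$ onto a Fuchsian group $G'$. We write $Y=\HH/G'$.

Two objects are attached to $h$. The least dilatation $K(h)$ of an equivariant
quasiconformal extension defines the Teichm\"uller distance
$d_T(\mathrm{id},h)=\frac12\log K(h)$. The pull-back $\LL_h$ of the Liouville
measure is a geodesic current, and these currents define Thurston's boundary
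(cf. \S 2). Hakobyan and \v Sari\'c \cite{HS1} related the two along the
geodesics of $T(\HH)$ obtained by vertically compressing a domain under a
graph. There $\LL_h/K(h)$ converges to a nonzero measured lamination. We find
the relation between $K(h)$ and $\LL_h$ at every point of every Teichm\"uller
space.

For a geodesic current $\alpha$ and $z,z'\in\HH$, let $k_\alpha(z,z')$ be the
$\alpha$-mass of the geodesics that pass at distance less than $1$ from both
$z$ and $z'$. Define
$$
N(\alpha)=\sup_u\int_X\int_{\HH}
\frac{k_\alpha(z,z')^2}{1+k_\alpha(z,z')}\,u(z)u(z')\,dA(z')\,dA(z),
$$
where $dA$ is the hyperbolic area and $u\geq 0$ runs over the $G$-invariant
functions with $\int_Xu^2dA=1$. Our main result is the following (cf. \S 5).

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that for every hyperbolic Riemann
surface $X$ and every $h\in T(X)$,
$$
C^{-1}N(\LL_h)\leq K(h)\leq C\,N(\LL_h).
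$$
Equivalently, $d_T(\mathrm{id},h)=\frac12\log N(\LL_h)+O(1)$, with an error
bound that depends neither on $h$ nor on the topology or geometry of $X$.
\end{theorem}

Since the base surface is arbitrary, this gives the distance between any two
points. There is also a form of the formula that is symmetric in $X$ and $Y$.
For a triple $\tau$ of distinct points of $\Sone$, let $\ctr(\tau)$ be the
center of the ideal triangle with vertices $\tau$. The {\it core} of $h$ is the
set of $(z,w)\in\HH\times\HH$ such that
$$
d(z,\ctr(\tau))<1\quad\mbox{and}\quad d(w,\ctr(h\tau))<1
$$
for some $\tau$. Let $\chi_h$ be its indicator function and $\|\chi_h\|$ the
norm of the integral operator $L^2(Y)\to L^2(X)$ with kernel $\chi_h$.

\begin{theorem}\label{thm:core}
There is an absolute constant $C$ such that for every hyperbolic Riemann
surface $X$ and every $h\in T(X)$,
$$
\big|\,d_T(\mathrm{id},h)-\log\|\chi_h\|\,\big|\leq C.
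$$
\end{theorem}

For surfaces of finite type, Kerckhoff \cite{Ker} expressed $K(h)$ exactly as
a supremum of ratios of extremal lengths, and \v Sari\'c \cite{Sa} extended
this to parabolic surfaces. Estimates by hyperbolic or combinatorial data are
due to Minsky \cite{Min} in the thin part and to Choi and Rafi \cite{CR} in the
thick part, both with additive error, and to Rafi \cite{Ra} in general, with
additive and multiplicative errors. The constants in these estimates depend on
the topology. For an arbitrary surface, the extension theorems of Beurling and
Ahlfors \cite{BA} and of Douady and Earle \cite{DE} bound $K(h)$ in terms of
the largest $\LL_h$-mass of a box of geodesics of fixed size. That quantity
determines $K(h)$ only up to an exponential gap. For instance, it has order $K$
for $x\mapsto \mathrm{sgn}(x)|x|^K$ and order $\log K$ for the inverse map. As
far as we know, Theorems \ref{thm:main} and \ref{thm:core} are new already for
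closed surfaces.

We turn to the limits of Teichm\"uller geodesics. On a closed surface a ray
with uniquely ergodic vertical foliation converges in Thurston's boundary
(cf. \cite{Mas}), while other rays may diverge (cf. \cite{Len}). In $T(\HH)$,
the result of \cite{HS1} was extended to all integrable quadratic differentials
in \cite{HS2}, and non-integrable examples were studied in \cite{HS3},
\cite{DH}. Let $\varphi\neq0$ be a holomorphic quadratic differential on $X$,
and let $h_\eps\in T(X)$ be given by $(x,y)\mapsto(x,\eps y)$ in its natural
parameter. If $\varphi$ is integrable, this is a Teichm\"uller ray and
$K(h_\eps)=1/\eps$ for $\eps\leq1$. Let $\mu_\varphi$ be the measured
lamination obtained by straightening the vertical trajectories in $\HH$, with
the transverse measure $dx/\ell$, where $\ell\leq\infty$ is the length of the
trajectory. The limit found in \cite{HS1}, \cite{HS2} persists in full
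generality, by a direct argument (cf. \S 6).

\begin{theorem}\label{thm:limit}
For every hyperbolic $X$ and every holomorphic $\varphi\neq0$ on $X$,
integrable or not, $\eps\LL_{h_\eps}\to\pi\mu_\varphi$ in the weak* topology as
$\eps\to0$.
\end{theorem}

The current $\LL_h$ grows at most linearly in $K(h)$. Thus a ray with
$\mu_\varphi\neq0$ converges to $[\mu_\varphi]$, and its currents grow at the
largest possible rate. Theorem \ref{thm:main} shows what such growth requires
of the limit. We write $\|k_\mu\|$ for the norm of the operator on $L^2(X)$
with kernel $k_\mu$.

\begin{theorem}\label{thm:rate}
There is an absolute constant $C$ with the following property. Let $\mu\neq0$
be a measured lamination on $X$. If $h_n\in T(X)$, $t_n\to\infty$ and
$\LL_{h_n}/t_n\to\mu$ in the weak* topology, then
$$
\liminf_{n\to\infty}K(h_n)/t_n\geq C^{-1}\|k_\mu\|.
$$
Conversely, if $X=\HH$ and $\|k_\mu\|<\infty$, there is such a sequence with
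$K(h_n)/t_n\leq C\|k_\mu\|$.
\end{theorem}

The contrast between $\HH$ and closed surfaces observed in \cite{HS1} turns out
to be governed by the Green function.

\begin{corollary}\label{cor:green}
If $X$ has a Green function, then $\LL_h/K(h)$ has a nonzero weak* limit along
some Teichm\"uller ray. If $X$ has no Green function, then
$\LL_{h_n}/K(h_n)\to0$ for every sequence with $K(h_n)\to\infty$.
\end{corollary}

Our last application concerns a Jordan curve $\gamma$ through $\infty$ that
satisfies the three point condition
\begin{equation}\label{eq:three}
\diam\gamma[a,b]\leq\kappa|a-b|\qquad\mbox{for all finite }a,b\in\gamma,
\end{equation}
where $\gamma[a,b]$ is the bounded arc between $a$ and $b$. Ahlfors \cite{Ah}
proved that $\gamma$ admits a quasiconformal reflection. His argument bounds
the dilatation by the exponential of a power of $\kappa$. Theorem
\ref{thm:core} gives the true order (cf. \S 7).

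\begin{theorem}\label{thm:three}
A curve satisfying (\ref{eq:three}) admits a $C\kappa^4$-quasiconformal
reflection, with $C$ absolute. The order $\kappa^4$ is best possible.
\end{theorem}

The core is modeled on Guirardel's core of two actions on trees \cite{Gu}, and
the use of triples as a substitute for an extension is classical
(cf. \cite{Tu}). To bound $K(h)$ from above we construct no homeomorphism.
Instead we apply the length-area method directly to the core. This is in the
spirit of D. Thurston's control of extremal length by non-injective maps of
graphs \cite{Th}. To bound $K(h)$ from below we charge each point of the core
to the graph of a quasiconformal extension. The weight that arises, $e^{-d}$,
just fails to be integrable on $\HH$. We recover the missing decay from the
fact that the fibers of the core are coarsely one-dimensional.

We make no attempt to optimize the constants. It would be interesting to know
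whether the converse in Theorem \ref{thm:rate} holds on every surface.

\section{Geodesic currents and Thurston's boundary}

The letters $C,c$ denote positive absolute constants which may change from line
to line. Any dependence on parameters is indicated. The metric $d$ on $\HH$ has
curvature $-1$, and we use both the disk model $\DD$ and the upper half-plane
model. We write $B(z,r)$ for an open hyperbolic disk, $|E|$ for the hyperbolic
area of $E\subset\HH$, and $E^+$ for the open $1$-neighborhood of $E$. The
harmonic measure $\omega(z,I)$ of an arc $I\subset\Sone$ is its visual angle at
$z$ divided by $2\pi$. Harnack's inequality reads
$\omega(z,I)\leq e^{d(z,z')}\omega(z',I)$.

\begin{definition}
The Teichm\"uller space $T(X)$ is the set of quasisymmetric maps $h$ of $\Sone$
for which $hGh^{-1}$ is Fuchsian, modulo post-composition with M\"obius maps.
\end{definition}

A {\it Teichm\"uller map} $f:X\to Y$ of dilatation $K>1$ has the form
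$x+iy\mapsto\sqrt K\,x+iy/\sqrt K$ in the natural parameters of holomorphic
quadratic differentials $\varphi$ on $X$ and $\psi$ on $Y$, both of area one.
Such a map is extremal. The points represented by a conformal map or a
Teichm\"uller map are dense in $T(X)$. In finite dimensions this is
Teichm\"uller's theorem. In general it follows from Strebel's frame mapping
theorem and Lakic's theorem on the density of Strebel points (cf. \cite{La},
\cite[Chapter 4]{GL}).

We also use two facts about a nonzero holomorphic quadratic differential on
$\DD$. A horizontal arc is a shortest path between its endpoints in the flat
metric, and it meets a vertical trajectory at most once
(cf. \cite[\S\S 14, 16]{Str}).

The space of geodesics of $\HH$ is $\Sone\times\Sone\setminus diag$. A {\it
geodesic current} on $X$ is a positive Radon measure on this space, invariant
under $G$ and under the exchange of the endpoints. It is a {\it measured
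lamination} if no two geodesics of its support cross. The {\it Liouville
measure} $\LL$ is $dx\,dy/(x-y)^2$ in the half-plane model, and
$\LL_h(E)=\LL(hE)$. Thurston's boundary of $T(X)$ consists of the projective
classes of bounded measured laminations (cf. \cite{Bon}, \cite{BS}). As in
\cite{HS1}, our limits are taken in the weak* topology. Teichm\"uller rays need
not converge in the finer uniform weak* topology of \cite{BS} (cf. \cite{HS2}).

A {\it box} is a product $Q=I\times J$ of disjoint closed arcs. A M\"obius map
puts it in the normal form
\begin{equation}\label{eq:normal}
I=[-\infty,0],\qquad J=[1,e^{l}],\qquad l=\LL(Q).
\end{equation}
Let $\m(Q)$ be the modulus of the family of curves in $\HH$ joining $I$ to $J$.
It is an increasing function of $\LL(Q)$, and by \cite[Lemma 3.3]{HS1},
\begin{equation}\label{eq:mod}
|\pi\,\m(Q)-\LL(Q)|\leq C.
\end{equation}

\section{The core of a quasisymmetric map}

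\subsection{Invariant kernels and their norms}
Fix $h\in T(X)$ and let $g\in G$ act on $\HH\times\HH$ by $(g,hgh^{-1})$.
Functions on $X$ and $Y$ are identified with their lifts. For an invariant
Borel kernel $k\geq0$ put
$$
kv(z)=\int_\HH k(z,w)v(w)\,dA(w),
$$
and let $\|k\|\leq\infty$ be the norm of $k:L^2(Y)\to L^2(X)$. The norm is
monotone in $k$. The case $h=\mathrm{id}$ gives kernels acting on $L^2(X)$.

A fundamental domain for the action on a product is obtained by restricting any
one of the variables to a fundamental domain. Hence
\begin{equation}\label{eq:unfold}
\int_X\int_\HH k\,dA(w)\,dA(z)=\int_Y\int_\HH k\,dA(z)\,dA(w).
\end{equation}
In particular, the adjoint $k^*$ is given by the transposed kernel.

\begin{lemma}[Schur's test]\label{lem:schur}
If $p$ and $q$ are positive functions on $X$ and $Y$ with $kq\leq ap$ and
$k^*p\leq bq$, then $\|k\|\leq\sqrt{ab}$.
\end{lemma}

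\begin{proof}
By the Cauchy--Schwarz inequality, $(kv)^2\leq ap\cdot k(v^2/q)$. Integrate
over $X$ and use (\ref{eq:unfold}).
\end{proof}

Take $p=q=1$. Then the kernel $e^{-2d(z,z')}$ has norm at most $C$, and the
indicator $P_r$ of $\{d(z,z')<r\}$ has norm at most $C(r)$, on every surface.

Let $f:\HH\to\HH$ be an equivariant $K$-quasiconformal map. By the compactness
of normalized $K$-quasiconformal maps, $f$ and $f^{-1}$ send sets of diameter
$r$ to sets of diameter at most $C(K,r)$, and
\begin{equation}\label{eq:qc}
d\big(f(\ctr(\tau)),\ctr(f\tau)\big)\leq C(K)
\end{equation}
for all triples $\tau$. By Schur's test, the indicator $P^f_r$ of
$\{d(f(z),w)<r\}$ satisfies
\begin{equation}\label{eq:Pf}
\|P_r^f\|\leq C(K,r).
\end{equation}

Put $\theta(t)=t^2/(1+t)$. This function is convex and increasing on
$[0,\infty)$, and
$$
t-1\leq\theta(t)\leq\min(t,t^2),\qquad \theta(st)\leq s^2\theta(t)\quad(s\geq1).
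$$
Since $k_\alpha$ is symmetric, $N(\alpha)=\|\theta\circ k_\alpha\|$.

The choice of the radius $1$ in our definitions is immaterial. Let
$\chi_{h,r}$ be defined as $\chi_h$ with both radii equal to $r$. Let
$\GG_r(z,z')$ be the set of geodesics meeting both $B(z,r)$ and $B(z',r)$, and
put $k_{\alpha,r}(z,z')=\alpha(\GG_r(z,z'))$.

\begin{lemma}\label{lem:radius}
For $r\geq1$ we have $\|\chi_{h,r}\|\leq C(r)\|\chi_h\|$ and
$\|\theta\circ k_{\alpha,r}\|\leq C(r)N(\alpha)$.
\end{lemma}

\begin{proof}
If $\tau$ is a triple for which $\chi_{h,r}(z,w)=1$, then $\chi_h=1$ on
$B(\ctr(\tau),1)\times B(\ctr(h\tau),1)$. Hence
$\chi_{h,r}\leq CP_{r+1}\chi_hP_{r+1}$, where the product is the composition of
kernels. Similarly, if a geodesic $g$ meets $B(z,r)$, then $g^+\cap B(z,r+1)$
contains a unit disk. So $k_{\alpha,r}(z,z')$ is at most $C(r)$ times the mean
of $k_\alpha$ over $B(z,r+1)\times B(z',r+1)$. Jensen's inequality gives
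$\theta\circ k_{\alpha,r}\leq C(r)P_{r+1}(\theta\circ k_\alpha)P_{r+1}$.
\end{proof}

\subsection{The fibers of the core}
Define
$$
S(z)=\{\ctr(h\tau):\ \ctr(\tau)\in B(z,1)\},\qquad F(z)=S(z)^+.
$$
Then $\chi_h(z,w)=1$ if and only if $w\in F(z)$. The triples with center in
$B(z,1)$ form a connected, relatively compact set, so $S(z)$ is connected and
bounded. Note also that $\chi_h(z,w)=\chi_{h^{-1}}(w,z)$.

A triple $\tau$ cuts $\Sone$ into three closed arcs, the {\it arcs of} $\tau$.
Each has harmonic measure $1/3$ at $\ctr(\tau)$. By Harnack's inequality,
\begin{equation}\label{eq:ninth}
\omega(z,I)>1/9\quad\mbox{if $I$ is an arc of $\tau$ and }d(z,\ctr(\tau))<1.
\end{equation}

\begin{lemma}\label{lem:arcs}
Choose one point in each arc of $\tau$. Then two of the chosen points subtend
an angle of at least $2\pi/3$ at $\ctr(\tau)$. The geodesic joining them meets
$B(\ctr(\tau),1)$.
\end{lemma}

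\begin{proof}
Otherwise the three points lie on an arc of angle less than $2\pi/3$, and such
an arc meets at most two arcs of $\tau$. A geodesic subtending an angle
$\beta\leq\pi$ at a point is at distance $s$ from it, where
$\cosh s=1/\sin(\beta/2)$. Thus $s<1$ as soon as $\beta\geq\pi/2$.
\end{proof}

The next lemma says that the fibers are coarsely one-dimensional, uniformly
in $h$.

\begin{lemma}\label{lem:thin}
For all $z,q\in\HH$ we have $\int_{F(z)}e^{-d(w,q)/2}\,dA(w)\leq C$.
\end{lemma}

\begin{proof}
Let $V\subset\Sone$ consist of nine points, equally spaced as seen from $z$. If
$\ctr(\tau)\in B(z,1)$, each arc of $\tau$ contains a point of $V$ by
(\ref{eq:ninth}). So each arc of $h\tau$ contains a point of $h(V)$. By Lemma
\ref{lem:arcs}, $F(z)$ lies in the $2$-neighborhood of the $36$ geodesics with
endpoints in $h(V)$. The orthogonal projection onto a geodesic does not
increase distances. Hence the integral over the $2$-neighborhood of one
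geodesic is at most $2\sinh 2\int_{\mathbb R}e^{-|s|/2}ds$.
\end{proof}

\section{The core and the Liouville current}

In this section we show that Theorems \ref{thm:main} and \ref{thm:core} are
equivalent.

\begin{proposition}\label{prop:equiv}
For every $X$ and $h\in T(X)$ we have
$c\|\chi_h\|^2\leq N(\LL_h)\leq C\|\chi_h\|^2$.
\end{proposition}

We need two estimates in the hyperbolic plane, one for each inequality.

\begin{lemma}\label{lem:neck}
For a box $Q=I\times J$, let $W(Q)$ be the set of $w\in\HH$ with
$\omega(w,I)\geq1/27$ and $\omega(w,J)\geq1/27$. Then
$|W(Q)|\leq C\theta(\LL(Q))$.
\end{lemma}

\begin{proof}
Use the normal form (\ref{eq:normal}). For $w\in W(Q)$ we have
$\pi/27\leq\arg w\leq26\pi/27$, so $|w-y|\geq c(|w|+y)$ for $y>0$. The Poisson
formula gives
$$
\frac1{27}\leq\omega(w,J)\leq C\int_1^{e^l}\frac{|w|\,dy}{(|w|+y)^2}
\leq C\min\Big(|w|,\frac{e^l}{|w|},l\Big).
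$$
Thus $W(Q)$ is empty unless $l\geq c$. In that case it lies in the part
$c\leq|w|\leq Ce^l$ of the sector, which has area at most
$C(1+l)\leq C\theta(l)$.
\end{proof}

\begin{lemma}\label{lem:segments}
For compact geodesic segments $\sigma_1,\sigma_2$, let
$\Lambda(\sigma_1,\sigma_2)$ be the Liouville measure of the geodesics meeting
both $\sigma_1^+$ and $\sigma_2^+$. Then
$$
\theta(\Lambda(\sigma_1,\sigma_2))\leq
C\int_{\sigma_1^+}\int_{\sigma_2^+}e^{-2d(w,w')}\,dA(w')\,dA(w).
$$
\end{lemma}

\begin{proof}
Let $p_0$ be a point of $\sigma_1$ closest to $\sigma_2$. Let $p_j$ be the
point of $\sigma_1$ at signed distance $j$ from $p_0$, for those integers $j$
for which it exists. Put
$$
d_j=d(p_j,\sigma_2),\qquad y_j=\sinh d_j,\qquad t_j=1/(1+y_j),
$$
so that $t_j/2\leq e^{-d_j}\leq t_j$. The disks $B(p_j,1/2)$ are disjoint, so
the double integral is at least $c\sum t_j^2$.

If $d_j>1$, then $\sigma_2^+$ lies in a half-plane at distance $d_j-1$ from
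$p_j$. A geodesic meeting this half-plane has an endpoint on its ideal
boundary, which has harmonic measure at most $Ct_j$ at $p_j$. Therefore the
geodesics meeting both $B(p_j,2)$ and $\sigma_2^+$ have Liouville measure at
most $Ct_j$. This is also true if $d_j\leq1$. The disks $B(p_j,2)$ cover
$\sigma_1^+$, so $\Lambda\leq C\sum t_j$.

Along a geodesic, the hyperbolic sine of the signed distance to the boundary of
a half-plane solves $y''=y$. The function $\sinh d(\cdot,\sigma_2)$ is the
supremum of $0$ and of these functions, over the half-planes containing
$\sigma_2$. It follows that
$$
y_{j+1}+y_{j-1}\geq2\cosh(1)\,y_j\geq3y_j.
$$
Since $y_0$ is minimal, induction gives $y_{j+1}\geq2y_j$ for $j\geq1$ and
$y_{j-1}\geq 2y_j$ for $j\leq-1$. So the terms with $y_j>1$ contribute at most
$Ct_0$ to $\sum t_j$. Let $n$ be the number of the remaining terms. If $n=0$,
then $\theta(\Lambda)\leq\Lambda^2\leq Ct_0^2$. If $n\geq1$, then
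$\theta(\Lambda)\leq\Lambda\leq Cn\leq C\sum t_j^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:equiv}]
The kernel of $\chi_h\chi_h^*$ is $|F(z)\cap F(z')|$. We claim that there is an
absolute $r$ such that $F(z)\cap F(z')$ is covered by at most $27$ sets $W(hQ)$
with $Q\subset\GG_r(z,z')$. Lemma \ref{lem:neck} then gives
$\chi_h\chi_h^*\leq C\,\theta\circ k_{\LL_h,r}$, and the first inequality
follows from Lemma \ref{lem:radius}.

To prove the claim, note that
\begin{equation}\label{eq:big}
\omega(z,I)\geq8/9\ \mbox{ and }\ w\in F(z)\quad\Longrightarrow\quad
\omega(w,hI)>1/9
\end{equation}
for every closed arc $I$. Indeed, take $\tau$ as in the definition of the core.
By (\ref{eq:ninth}) the complement of $I$ contains at most one point of $\tau$.
So $I$ contains an arc of $\tau$, and (\ref{eq:ninth}) applies to its image.

Normalize $z=i$ and $z'=iD$ with $D\geq1$. Suppose first that $D\geq200$. Take
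$I=[-10,10]$ and $J=\{|x|\geq D/10\}\cup\{\infty\}$. Then $\omega(z,I)$ and
$\omega(z',J)$ exceed $8/9$, so $F(z)\cap F(z')\subset W(hI\times hJ)$. The
endpoints of a geodesic of $I\times J$ subtend an angle at least $c$ at both
$z$ and $z'$, so $I\times J\subset\GG_r(z,z')$.

Suppose now that $D<200$. Divide $\Sone$ into $27$ arcs $I_j$ of equal harmonic
measure at $z$. Let $J_j$ be the union of the $24$ arcs disjoint from $I_j$.
Again $I_j\times J_j\subset\GG_r(z,z')$ for an absolute $r$. Given $w\in F(z)$,
choose $j$ with $\omega(w,hI_j)\geq1/27$. By (\ref{eq:big}) we have
$w\in W(hI_j\times hJ_j)$. This proves the claim.

For the second inequality, attach to a box $Q=I\times J$ the segment
$\sigma(Q)$ which equals $[i,ie^l]$ in the normal form (\ref{eq:normal}). If
$x\in I$ and $y\in J$, then $x$ and $y$ subtend an angle at least $\pi/2$ at
$iy$. So every geodesic of $Q$ meets $\sigma(Q)^+$. Moreover, $iy$ is at
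distance less than $1$ from the center of the triple formed by $y$ and the
endpoints of $I$.

Cover the geodesics meeting $B(i,1)$ by a fixed finite family of boxes. Move
this family by an isometry taking $i$ to $z$, call the resulting boxes
$Q_j(z)$, and put $\sigma_j(z)=\sigma(hQ_j(z))$. Then
$$
k_{\LL_h}(z,z')\leq\sum_{j,j'}\Lambda(\sigma_j(z),\sigma_{j'}(z')).
$$
For $Q_j(z)=I\times J$, the triples formed by the endpoints of $I$ and a point
of $J$ have centers at distance at most $C$ from $z$. Hence
$\chi_{h,r}(z,\cdot)=1$ on $\sigma_j(z)^+$ for an absolute $r$. The sum above
has a bounded number of terms, so Lemma \ref{lem:segments} gives
$$
\theta(k_{\LL_h}(z,z'))\leq
C\iint\chi_{h,r}(z,w)\,e^{-2d(w,w')}\chi_{h,r}(z',w')\,dA(w)\,dA(w').
$$
Thus $N(\LL_h)\leq C\|\chi_{h,r}\|^2\leq C\|\chi_h\|^2$.
\end{proof}

\section{The core and the extremal dilatation}

We first bound $\|\chi_h\|$ by the dilatation of an arbitrary extension. We
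then prove the opposite inequality for Teichm\"uller maps, and obtain the
general case by approximation.

\subsection{An estimate for all extensions}
Let $f$ be an equivariant $K$-quasiconformal extension of $h$. Denote by
$\|Df\|$ the norm of its differential for the hyperbolic metrics.

\begin{lemma}\label{lem:charge}
If $\chi_h(z,w)=1$, then
$$
\int_\HH e^{-d(z,p)-d(w,f(p))}\,\|Df(p)\|\,dA(p)\geq c.
$$
\end{lemma}

\begin{proof}
Take $\tau$ as in the definition of the core. Choose disk coordinates in the
source and the target in which both $\tau$ and $h\tau$ are the cube roots of
unity. Replacing $z$ and $w$ by $0$ changes the integral by a factor of at most
$e^2$. Let $|Df|$ be the Euclidean norm of the differential. We have
$$
e^{-d(0,p)}\geq\frac{1-|p|^2}{4},\qquad
\|Df\|\,dA=\frac{4\,|Df|\,dxdy}{(1-|p|^2)(1-|f(p)|^2)}.
$$
So it suffices to show that $\int_\DD|Df|\,dxdy\geq c$.

The map $f$ lies in $W^{1,2}(\DD)$ and is continuous on $\overline\DD$. If $a$
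is its mean over $\DD$, the trace and Poincar\'e inequalities in $W^{1,1}$ give
$$
\int_{\Sone}|h(\zeta)-a|\,|d\zeta|\leq C\int_\DD|Df|\,dxdy.
$$
For every $\zeta$, the points $h(e^{2\pi ij/3}\zeta)$, $j=0,1,2$, lie one in
each arc of $h\tau$. By Lemma \ref{lem:arcs}, two of them are at least $\sqrt3$
apart. So the sum of their distances to $a$ is at least $\sqrt3$, and the left
side is at least $2\pi/\sqrt3$.
\end{proof}

\begin{proposition}\label{prop:lower}
For every $X$ and $h\in T(X)$ we have $\|\chi_h\|\leq C\sqrt{K(h)}$.
\end{proposition}

\begin{proof}
Let $u\in L^2(X)$ and $v\in L^2(Y)$ be nonnegative. Define $\tilde u\geq0$ by
$$
\tilde u(p)^2=\int_\HH u(z)^2e^{-\frac32d(z,p)}\,dA(z),
$$
and define $\tilde v$ in the same way. The weight is integrable on $\HH$, so
(\ref{eq:unfold}) gives $\|\tilde u\|_2\leq C\|u\|_2$ and
$\|\tilde v\|_2\leq C\|v\|_2$. For $p,q\in\HH$ put
$$
H(p,q)=\iint_{\HH\times\HH}\chi_h(z,w)u(z)v(w)\,e^{-d(z,p)-d(w,q)}\,dA(z)\,dA(w).
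$$
By the Cauchy--Schwarz inequality, $H(p,q)^2$ is at most
$$
\iint\chi_h\,u(z)^2e^{-\frac32d(z,p)-\frac12d(w,q)}\ \cdot\
\iint\chi_h\,v(w)^2e^{-\frac12d(z,p)-\frac32d(w,q)}.
$$
In the first factor we integrate in $w$ using Lemma \ref{lem:thin}. In the
second we integrate in $z$ using the same lemma for $h^{-1}$. The result is
$$
H(p,q)\leq C\,\tilde u(p)\tilde v(q).
$$

Now insert the inequality of Lemma \ref{lem:charge} into
$\int_Xu\cdot\chi_hv\,dA$. We obtain an integral in $(z,w,p)$ whose integrand
is invariant under the diagonal action of $G$. As in (\ref{eq:unfold}), we may
restrict $p$ to a fundamental domain in place of $z$. Hence
$$
\int_Xu\cdot\chi_hv\,dA\leq C\int_XH(p,f(p))\|Df(p)\|\,dA(p)
\leq C\int_X\tilde u\cdot(\tilde v\circ f)\,\|Df\|\,dA.
$$
Since $\|Df\|^2$ is at most $K$ times the Jacobian of $f$, the last integral is
at most $\sqrt K\,\|\tilde u\|_2\|\tilde v\|_2$. It remains to take $f$
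extremal.
\end{proof}

\subsection{Teichm\"uller maps}
Let $\psi\neq0$ be a holomorphic quadratic differential on $\HH$. Write its
flat metric as $|\psi|^{1/2}=v\,ds$, where $ds$ is the hyperbolic length
element, and let $d_\psi$ be the flat distance. In a disk coordinate centered
at $p$ the function $|\psi|^{1/2}$ is subharmonic. Therefore
\begin{equation}\label{eq:submean}
\sup_{B(p,1/4)}v\leq C\int_{B(p,1)}v\,dA.
\end{equation}

\begin{lemma}\label{lem:diam}
The $d_\psi$-diameter of a bounded connected set $S\subset\HH$ is at most
$C\int_{S^+}v\,dA$.
\end{lemma}

\begin{proof}
Let $\{p_j\}$ be a maximal subset of $S$ with mutual distances at least $1/4$.
The disks $B(p_j,1/4)$ cover $S$ and have connected union. So the
$d_\psi$-diameter of $S$ is at most the sum of their $d_\psi$-diameters. Apply
(\ref{eq:submean}), noting that the disks $B(p_j,1)\subset S^+$ have bounded
overlap.
\end{proof}

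\begin{proposition}\label{prop:upper}
If $h$ is represented by a Teichm\"uller map of dilatation $K$, then
$\sqrt K\leq C\|\chi_h\|$.
\end{proposition}

\begin{proof}
Let $f$ be the lift of the Teichm\"uller map that extends $h$, and let
$\varphi,\psi$ be its differentials. Write $|\varphi|^{1/2}=u\,ds$ and
$|\psi|^{1/2}=v\,ds$. Then $u$ and $v$ have norm one in $L^2(X)$ and $L^2(Y)$.
Put $U=\chi_hv$. By Lemma \ref{lem:diam}, the $d_\psi$-diameter of $S(z)$ is at
most $CU(z)$.

Let $\gamma\subset\HH$ be a horizontal arc of $\varphi$ whose hyperbolic length
is an integer $n\geq 1$. Divide it by points $p_0,\dots,p_n$ into arcs
$\gamma_1,\dots,\gamma_n$ of hyperbolic length one. Choose a triple $\tau_j$
with center $p_j$ and put $w_j=\ctr(h\tau_j)$. Choose an interior point $z_j$
of $\gamma_j$ with $U(z_j)\leq\int_{\gamma_j}U\,ds$. Both $w_{j-1}$ and $w_j$
belong to $S(z_j)$, and therefore
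$$
d_\psi(w_0,w_n)\leq C\sum_{j=1}^nU(z_j)\leq C\int_\gamma U\,ds.
$$

By (\ref{eq:qc}) there is $R=R(K)$ with $w_j\in B(f(p_j),R)$. Put
$E=P^f_{R+1}v$, which lies in $L^2(X)$ by (\ref{eq:Pf}). Lemma \ref{lem:diam}
gives $d_\psi(w_j,f(p_j))\leq CE(p_j)$. The arc $f(\gamma)$ is horizontal for
$\psi$, so it is a shortest path. We conclude that
\begin{equation}\label{eq:arc}
\sqrt K\int_\gamma u\,ds=d_\psi(f(p_0),f(p_n))
\leq C\int_\gamma U\,ds+CE(p_0)+CE(p_n).
\end{equation}
The constant $C$ is absolute. The radius $R(K)$ enters only through the last
two terms, which we now remove by averaging.

Discard from $X$ the zeros of $\varphi$ and the countably many horizontal
trajectories ending at them. Let $\hat X$ be the set of horizontal tangent
vectors of hyperbolic length one at the remaining points. It is a double cover
of a subset of full measure. Motion along the trajectories at unit hyperbolic
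speed is a flow on $\hat X$. It is defined for all times because the hyperbolic
metric is complete. In a natural parameter $x+iy$ its generator is
$\pm u\,\partial_x$, and $u\,dA=u^{-1}dxdy$. So the flow preserves the lift of
the $\sigma$-finite measure $u\,dA$.

Apply (\ref{eq:arc}) to lifts of the orbit segments of duration $n$, and
integrate over the initial vector with respect to this measure. We obtain
$$
n\sqrt K\int_Xu^2\,dA\leq Cn\int_XUu\,dA+C\int_XEu\,dA.
$$
The last integral is finite. Dividing by $n$ and letting $n\to\infty$ gives
$\sqrt K\leq C\|U\|_2\leq C\|\chi_h\|$.
\end{proof}

The inequality also holds for $h=\mathrm{id}$ and $K=1$. In that case
$\chi_h\geq P_1$. Take a disk $B$ of radius $1/2$ and put
$u=(\sum_{g\in G}1_{gB})^{1/2}$. Then $\int_Xu^2dA=|B|$ and
$u(z)u(w)\geq\sum_g1_{gB}(z)1_{gB}(w)$. It follows that
$\int_Xu\cdot P_1u\,dA\geq|B|^2$, so $\|P_1\|\geq|B|$.

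\subsection{General quasisymmetric maps}
Let $h\in T(X)$ be arbitrary. By the density statement of \S 2, there is
$h_1\in T(X)$, represented by a conformal map or a Teichm\"uller map, such that
$h_1\circ h^{-1}$ has an equivariant $2$-quasiconformal extension $f$. In
particular $K(h)\leq2K(h_1)$.

Suppose that $\tau$ is a triple for which $\chi_{h_1}(z,w_1)=1$. Every
$w\in B(\ctr(h\tau),1)$ satisfies $\chi_h(z,w)=1$. By (\ref{eq:qc}) and the
distortion bound preceding it, it also satisfies $d(f(w),w_1)<r$ for an
absolute $r$. Hence $\chi_{h_1}\leq C\chi_hP^f_r$, and (\ref{eq:Pf}) gives
$\|\chi_{h_1}\|\leq C\|\chi_h\|$. Therefore
$$
K(h)\leq2K(h_1)\leq C\|\chi_{h_1}\|^2\leq C\|\chi_h\|^2.
$$
Together with Proposition \ref{prop:lower}, this proves Theorem \ref{thm:core}.
Theorem \ref{thm:main} follows by Proposition \ref{prop:equiv}.

\section{The limits of Teichm\"uller geodesics}

\subsection{Vertical families}
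Lift $\varphi$ to $\DD$. A vertical trajectory is {\it regular} if it does not
end at a zero. Choose a Borel subset $E$ of a countable union of horizontal
arcs which meets each regular vertical trajectory exactly once and meets no
other. Let $\ell(x)$ be the $\varphi$-length of the trajectory through
$x\in E$. As in \cite[Lemma 4.1]{HS1}, the trajectories through a Borel set
$E'\subset E$ form a family of modulus $\int_{E'}dx/\ell(x)$.

For a box $Q=I\times J$, let $E_Q$ consist of those $x\in E$ whose trajectory
joins $I$ to $J$. The lamination $\mu_\varphi$ is defined by
$$
\mu_\varphi(Q)=\int_{E_Q}\frac{dx}{\ell(x)}.
$$
This number is finite, being at most $\m(Q)$.

\begin{proof}[Proof of Theorem \ref{thm:limit}]
By (\ref{eq:mod}), it suffices to show that $m_\eps=\eps\,\m(h_\eps Q)$ tends
to $\mu_\varphi(Q)$ for every box $Q=I\times J$. The compression multiplies
$\ell$ by $\eps$, so $m_\eps\geq\mu_\varphi(Q)$. It is
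$1/\eps$-quasiconformal, so $m_\eps\leq\m(Q)$. Assume that $m_\eps\to m>0$
along a sequence. We must show that $m\leq\mu_\varphi(Q)$.

Map the compressed quadrilateral conformally onto a rectangle, and pull back
the coordinate along the sides corresponding to $I$ and $J$. After scaling we
get a continuous Sobolev function $v_\eps:\overline\DD\to[0,1]$. It equals $0$
and $1$ on the two closed arcs $I',J'$ complementary to $I\cup J$, and each of
its level sets is an arc from $I$ to $J$. In the natural parameter of
$\varphi$,
\begin{equation}\label{eq:energy}
\iint\big((\partial_xv_\eps)^2+\eps^{-2}(\partial_yv_\eps)^2\big)\,dxdy
=\frac1{m_\eps}.
\end{equation}

If $r<\frac12\dist(I,J)$, every value that $v_\eps$ takes in a Euclidean disk
of radius $r$ is taken on the boundary circle of that disk. The Dirichlet
integrals are bounded by (\ref{eq:energy}), so the Courant--Lebesgue lemma
shows that the $v_\eps$ are equicontinuous on $\overline\DD$. A subsequence
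converges to a function $v$, uniformly and weakly in $W^{1,2}$. By
(\ref{eq:energy}), $\partial_yv=0$. Thus $v$ is constant on vertical
trajectories and locally absolutely continuous on horizontal arcs, and
$$
\int_Ev'(x)^2\ell(x)\,dx\leq1/m.
$$

By the coarea formula, for almost every $t\in(0,1)$ the set $\{v=t\}\cap\DD$
has finite Euclidean length, contains no zero of $\varphi$, and is locally a
finite union of vertical arcs. Its components are then regular trajectories
with endpoints on $\Sone\setminus(I'\cup J')$. It separates $I'$ from $J'$, so
one of its components does, and this component joins $I$ to $J$. Hence
$v(E_Q)$ has full measure in $(0,1)$. Since $v'=0$ almost everywhere on
$\{\ell=\infty\}$, the Cauchy--Schwarz inequality gives
$$
1\leq\Big(\int_{E_Q}|v'|\,dx\Big)^2\leq\frac1m\int_{E_Q}\frac{dx}{\ell(x)}
=\frac{\mu_\varphi(Q)}m,
$$
as required.
\end{proof}

\subsection{The rate of approach to Thurston's boundary}

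\begin{proof}[Proof of Theorem \ref{thm:rate}]
The set $\GG_1(z,z')$ is open and $\theta(t)\geq t-1$. Hence
$$
\liminf_{n\to\infty}t_n^{-1}\theta(k_{\LL_{h_n}}(z,z'))\geq k_\mu(z,z').
$$
Fatou's lemma gives $\|k_\mu\|\leq\liminf N(\LL_{h_n})/t_n$, and the first
assertion follows from Theorem \ref{thm:main}.

Now let $X=\HH$ and $\|k_\mu\|<\infty$. Divide $\Sone$ into finitely many small
arcs $I_i$, so that the geodesics ending at the division points have
$\mu$-measure zero. Consider the unordered pairs of non-adjacent arcs with
$m_{ij}=\mu(I_i\times I_j)>0$. Since $\mu$ is a lamination, they can be joined
by disjoint cross-cuts. The doubles of these cross-cuts are disjoint,
non-peripheral and pairwise non-homotopic curves on the sphere punctured at the
division points.

By Strebel's theorem \cite[\S 21]{Str}, there is an integrable holomorphic
quadratic differential $\varphi$ on this punctured sphere with closed vertical
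trajectories, whose cylinders lie in these homotopy classes and have moduli
proportional to the $m_{ij}$. It is unique up to a positive factor, hence
symmetric in $\Sone$. So $\DD$ is divided into rectangles whose vertical
trajectories join $I_i$ to $I_j$, and
$\mu_\varphi(I_i\times I_j)=\lambda m_{ij}$ for some $\lambda>0$. Let
$\ell_{ij}$ be the length of these trajectories and write
$|\varphi|^{1/2}=u\,ds$ on $\DD$.

Closed trajectories minimize length in their homotopy class. By
(\ref{eq:submean}), every hyperbolic geodesic $g$ joining the interiors of
$I_i$ and $I_j$ therefore satisfies
$\ell_{ij}\leq\int_gu\,ds\leq C\int_{g^+}u\,dA$. Consequently
$$
\|u\|_2^2=\lambda\sum m_{ij}\ell_{ij}^2
\leq C\lambda\int\Big(\int_{g^+}u\,dA\Big)^2d\mu(g)
=C\lambda\int_\HH u\cdot k_\mu u\,dA
\leq C\lambda\|k_\mu\|\,\|u\|_2^2.
$$
Thus $1/\lambda\leq C\|k_\mu\|$. Put $t=\pi\lambda/\eps$. Then
$K(h_\eps)/t\leq C\|k_\mu\|$, and $\LL_{h_\eps}/t\to\mu_\varphi/\lambda$ by
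Theorem \ref{thm:limit}. As the mesh of the division tends to zero,
$\mu_\varphi/\lambda\to\mu$. A diagonal sequence has the required properties.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:green}]
Suppose that $X$ has no Green function. Then there are smooth compactly
supported functions $0\leq\phi_n\leq1$ with $\|\nabla\phi_n\|_2\leq2^{-n}$,
where $\phi_n=1$ on the $n$-th set of an exhaustion. The function
$\phi=\sum(1-\phi_n)$ is proper. Put $u=|\nabla\phi|+u_0$, where
$u_0\in L^2(X)$ is positive and continuous. Then $u\in L^2(X)$.

Every curve of infinite hyperbolic length has $\int u\,ds=\infty$, because
either $\phi$ is unbounded on it or it stays in a compact subset of $X$.
Applying this to the equidistant curves of a geodesic $g$ gives
$\int_{g^+}u\,dA=\infty$. So for every current $\mu\neq0$ the function
$k_\mu u$ is infinite on a nonempty open set, and $\|k_\mu\|=\infty$. By
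(\ref{eq:mod}) the currents $\LL_{h_n}/K(h_n)$ are bounded on each box. The
first part of the preceding proof applies to any current, and it shows that all
their weak* limit points are zero.

Suppose that $X$ has a Green function. Then there is an integrable $\varphi$
whose vertical trajectories that are neither closed nor recurrent cover a set
of positive area. If $G$ is of the first kind, this follows from the theorem of
\v Sari\'c \cite{Sa} that an infinite surface is parabolic if and only if, for
every integrable holomorphic quadratic differential, the trajectories which are
cross-cuts cover a null set. If $G$ is of the second kind, $X$ carries a
nonconstant harmonic function $U$ with finite Dirichlet integral. We then take
$\varphi=-(\partial U)^2$, so that $U$ is strictly monotone along the vertical
trajectories.

By Poincar\'e recurrence, almost all of these trajectories have finite length.
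Their lifts to $\DD$ thus form a family of positive modulus. The lifts of
infinite Euclidean length have modulus zero. So do the lifts with coinciding
endpoints: loops based at different points of $\Sone$ bound disjoint domains,
so only countably many base points occur. Hence $\mu_\varphi\neq0$, and Theorem
\ref{thm:limit} applies.
\end{proof}

\section{Reflections in quasicircles}

\subsection{The upper bound}
Let $\gamma$ satisfy (\ref{eq:three}), and let $\Omega_1,\Omega_2$ be its
complementary domains. Identify $\Omega_1$ with $\HH$ conformally and
$\Omega_2$ with $\HH$ anticonformally. By \cite{Ah}, the identity of $\gamma$
becomes a point $h\in T(\HH)$. The least dilatation of a reflection in $\gamma$
is $K(h)$. We regard $\chi_h$ as a function on $\Omega_1\times\Omega_2$ and
write $\delta(z)=\dist(z,\gamma)$.

\begin{lemma}\label{lem:near}
If $\chi_h(z,w)=1$, then $|z-w|\leq C\kappa\min(\delta(z),\delta(w))$.
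\end{lemma}

\begin{proof}
By Koebe's theorem, moving a point by hyperbolic distance less than $1$
displaces it by at most $C\delta$ and changes $\delta$ by a bounded factor.
Also $\delta(z),\delta(w)\leq|z-w|$. So we may assume that $z$ and $w$ are the
centers in $\Omega_1$ and $\Omega_2$ of a triple of finite points
$a_1,a_2,a_3$, in this order on $\gamma$. Let $r$ be the smaller of the
diameters of $\gamma[a_1,a_2]$ and $\gamma[a_2,a_3]$.

Beurling's projection theorem (cf. \cite[Chapter III]{GM}) gives
$$
\omega\big(z,\{|\zeta-a_2|\leq r\}\big)\leq C\Big(\frac r{|z-a_2|}\Big)^{1/2},
\qquad
\omega\big(z,\{|\zeta-z|\geq t\delta(z)\}\big)\leq Ct^{-1/2},
$$
and the same holds for $w$. Each arc of the triple has harmonic measure $1/3$.
So the first estimate gives $|z-w|\leq|z-a_2|+|w-a_2|\leq Cr$. By the second,
each of the three arcs contains a point within $C\delta(z)$ of $z$. The point
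on the unbounded arc and one of the other two bound an arc containing
$\gamma[a_1,a_2]$ or $\gamma[a_2,a_3]$. Hence $r\leq C\kappa\delta(z)$ by
(\ref{eq:three}). In the same way $r\leq C\kappa\delta(w)$.
\end{proof}

Let $L=C\kappa$ be the factor in Lemma \ref{lem:near}. We have
$dA\leq4\delta^{-2}dxdy$, and $1/\delta(w)\leq L/|z-w|$ on the core. Therefore
$$
\int_{\Omega_2}\chi_h(z,w)\delta(w)\,dA(w)
\leq4L\int_{|w-z|\leq L\delta(z)}\frac{dxdy}{|w-z|}=8\pi L^2\delta(z).
$$
The same holds with $z$ and $w$ exchanged. Lemma \ref{lem:schur} with
$p=q=\delta$ gives $\|\chi_h\|\leq8\pi L^2$, and Theorem \ref{thm:core} gives
$K(h)\leq C\kappa^4$.

\subsection{Sharpness}
Join the segments $[0,n]\times\{10j\}$, $0\leq j\leq2n$, by semicircles placed
alternately on the right and on the left. Extend the first segment to the left
and the last to the right by horizontal rays. Parametrize the resulting curve
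$\sigma$ by arc length so that the part between the rays is $\sigma([0,T])$.
Then $T\geq n^2$, and $\sigma([0,T])$ has diameter at most $Cn$. The map
$$
\Phi(s,t)=\sigma(s)+it\sigma'(s)
$$
is a locally $2$-bi-Lipschitz embedding of $\mathbb R\times[-2,2]$.

Let $Z$ be the polygonal line which comes from $s=-\infty$ along $t=-1$, passes
through the vertices $(T,-1)$, $(T,0)$, $(0,0)$, $(0,1)$, and leaves along
$t=1$ towards $s=+\infty$. Put $\gamma=\Phi(Z)\cup\{\infty\}$. For all finite
$a,b\in\gamma$ we have $\diam\gamma[a,b]\leq|a-b|+Cn$. If $|a-b|<1/10$, then
$a$ and $b$ come from equal or adjacent edges of $Z$, and
$\diam\gamma[a,b]\leq C|a-b|$. So (\ref{eq:three}) holds with $\kappa=Cn$.

Label the complementary domains so that $\Omega_1$ contains
$\Phi((0,T)\times(-1,0))$ and $\Omega_2$ contains $\Phi((0,T)\times(0,1))$.
Define $v$ on $\overline\Omega_2$ by $v=1-s/T$ on $\Phi([0,T]\times[0,1])$ and
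$v=0$ elsewhere. It is continuous, and its Dirichlet integral is at most $C/T$.

Let $f$ be a $K$-quasiconformal reflection in $\gamma$. The Dirichlet integral
of $v\circ f$ over $\Omega_1$ is at most $CK/T$. On the other hand, $v\circ f$
changes by at least $1/2$ along each segment $\Phi(\{s\}\times[-1,0])$ with
$0<s<T/2$. So this integral is at least $cT$. Hence
$K\geq cT^2\geq c\kappa^4$, which completes the proof of Theorem
\ref{thm:three}.

\end{document}
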